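\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\O{{\mathcal O}}
\def\B{{\mathcal B}}
\def\LL{{\mathcal L}}
\def\UU{\overline{\mathcal A}}
\def\aa{{\mathfrak a}}
\def\bb{{\mathfrak b}}
\def\cc{{\mathfrak c}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\lf{{\mathfrak l}}
\def\n{{\mathfrak n}}
\def\tf{{\mathfrak t}}
\def\yy{{\mathfrak y}}
\def\tZ{\widetilde Z}
\def\tG{\widetilde G}
\def\Ad{\operatorname{Ad}}
\def\ord{\operatorname{ord}}
\def\Span{\operatorname{span}}
\def\lla{\langle\!\langle}
\def\rra{\rangle\!\rangle}

\begin{document}

\title{Weyl Covers and Cluster Structures for Arbitrary Belavin--Drinfeld Data}
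\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gekhtman, Shapiro and Vainshtein conjectured that every Poisson bracket on a simple Lie group defined by a pair of Belavin--Drinfeld R-matrices is compatible with a generalized cluster structure. We show that ordinary cluster structures exist for all such data once the eigenvalues of a certain monodromy are adjoined. For every simply connected semisimple group $G$ and every pair of Belavin--Drinfeld triples, $\O(G)$ is the ring of invariants of a Weyl group acting on the degree zero part of a compatible graded upper cluster algebra. The same holds for Drinfeld doubles, and for each of the Poisson strata of $G$ that take the place of double Bruhat cells. The proof rests on a general criterion: on a factorial Poisson variety with an open torus orbit of symplectic leaves, every invariant open log-canonical torus comes from a regular complete cluster structure.
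\end{abstract}

\maketitle

\section{Introduction}

One of the first theorems about cluster algebras \cite{FZ2} says that the coordinate ring of every double Bruhat cell in a simply connected semisimple group $G$ is an upper cluster algebra \cite{BFZ}. These cells are the torus orbits of symplectic leaves of the standard Poisson--Lie bracket, and their clusters are log-canonical \cite{KZ,GSVbook}. The standard bracket is the simplest member of the family classified by Belavin and Drinfeld \cite{BD}. Gekhtman, Shapiro and Vainshtein conjectured that the bracket attached to any pair of Belavin--Drinfeld R-matrices is compatible with a regular complete, possibly generalized, cluster structure on $G$ \cite{GSVconj,GSVple}. There are parallel conjectures for the Drinfeld double and the Poisson dual, see \cite{GV}.

For the pairs called aperiodic, the conjecture is known for $SL_n$ \cite{GSVple,GSVuni} and $Sp_{2n}$ \cite{ES}; see \cite{LV} for related results on rectangular matrices. Aperiodicity is a serious restriction. For instance, it excludes every nonstandard Poisson--Lie bracket on a group with $w_0=-1$. Periodic data lead to the generalized exchange relations of \cite{CS}. A determinantal source of such relations was found in \cite{GSVper}, together with an example on $GL_6$, and one infinite family on $GL_n$ is treated in \cite{GSVbir}. Doubles and duals have been treated in type $A$ \cite{GSVdouble,GSVper,Vo,GV}. We know of no published construction for nonstandard periodic data in other types, and of no analog of the theorem of \cite{BFZ} for the smaller strata of a general Belavin--Drinfeld bracket.

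The exchange polynomial of \cite{GSVper} is obtained by evaluating $\det(\lambda Y+\mu X)$ at two monomials. It therefore splits into binomials once the eigenvalues of the pencil are adjoined. In this paper we show that adjoining eigenvalues works for all Belavin--Drinfeld data. Every pair of triples determines a partition of $G$ into finitely many Poisson strata, which are the double Bruhat cells in the standard case. Each stratum carries a monodromy, and choosing a flag fixed by the monodromy defines a cover of the stratum whose Galois group is a Weyl group. Our main result, Theorem~\ref{main}, says that \emph{the cover of every stratum, and the resulting finite cover of $G$ itself, carries a compatible graded cluster structure}. Thus the coordinate ring of $G$, or of any stratum, is the ring of Weyl group invariants in the degree zero part of an ordinary upper cluster algebra. There is no restriction on the Lie type, the triples or the stratum, and Drinfeld doubles are a special case. This is a uniform substitute for the conjecture and not its literal form: for periodic data we do not construct a generalized cluster structure on $G$ itself.

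The exchange relations are never computed. We prove instead that they are forced by the bracket, and that regularity and completeness follow. In its simplest form (Theorem~\ref{criterion}) this is a criterion that applies to any factorial Poisson variety with an open torus orbit of leaves.

Several ideas come from earlier work. Recovering a cluster structure from a log-canonical chart is the program of \cite{GSV1}; it was carried out for Poisson nilpotent algebras in \cite{GY}. Mutations were interpreted as blow-ups in \cite{GHK}, and Hacking and Keel \cite{HK} explained that a log symplectic form forces the centers of a toric model to be of cluster type. Our Lemma~\ref{wall} is a Poisson version of their observation. The strata come from the description of symplectic leaves and double cosets in \cite{Ya,LY}, and we construct them in the manner of \cite{Lu}. On the open stratum, our Poisson map is a form of the map found in \cite{GSVuni}. Weyl group invariants of a cluster Poisson algebra were used in \cite{GS,Sh} to describe the dual of the standard Poisson--Lie group.

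Section~\ref{prelim} fixes the cluster terminology, and Section~\ref{charts} contains the general criterion. The strata are defined in Section~\ref{strata}. The main theorem is proved in Section~\ref{mainsec}, and Section~\ref{examples} applies it to Poisson--Lie groups and their doubles. The proofs of the geometric statements about strata are collected in Section~\ref{proofs}.

\section{Cluster structures and compatible brackets}\label{prelim}

We work over $\C$. A \emph{seed} $\Sigma$ consists of an extended cluster $(x_i)$, which freely generates a field, and an integer matrix $B=(b_{ik})$. The rows of $B$ are labeled by all the variables and the columns by the mutable ones, and the square part of $B$ is skew-symmetrizable. The mutation $\mu_k$ replaces $x_k$ by the variable $x_k'$ given by
\[
x_kx_k'=\prod_{b_{ik}>0}x_i^{b_{ik}}+\prod_{b_{ik}<0}x_i^{-b_{ik}},
\]
and changes $B$ by the usual rule \cite{FZ2}. Some of the frozen variables are declared invertible. Let $\LL(\Sigma)$ be the ring of Laurent polynomials in the extended cluster in which the other frozen variables have nonnegative exponents. The \emph{upper cluster algebra} $\UU$ is the intersection of these rings over the mutation class of $\Sigma$. If $B$ has full rank, then
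\begin{equation}\label{upper}
\UU=\LL(\Sigma)\cap\bigcap_k\LL(\mu_k\Sigma).
\end{equation}
This is \cite[Corollary 1.9]{BFZ} when all frozen variables are invertible. The general case follows, since mutations do not change the order of vanishing along a frozen variable.

A bracket is \emph{log-canonical} in an extended cluster if $\{x_i,x_j\}=\omega_{ij}x_ix_j$ with constant $\omega_{ij}$. It is \emph{compatible} with $\Sigma$ if this holds throughout the mutation class. By \cite[Theorem 4.5]{GSVbook}, a log-canonical bracket is compatible provided that
\begin{equation}\label{compat}
\sum_i b_{ik}\omega_{ij}=e_k\delta_{kj}\quad\text{with } e_k\ne0 .
\end{equation}

A \emph{graded cluster structure} on a variety $X$ consists of the following data: a seed with $B$ of full rank; a grading of its variables by a lattice, for which the exchange polynomials are homogeneous; and an identification of $\C(X)$ with the field generated by the Laurent monomials of degree zero, under which $\O(X)=\UU_0$. It is compatible with a bracket on $X$ if that bracket is the restriction of one compatible with the seed. With the trivial grading, this is a regular complete cluster structure in the sense of \cite{GSVconj}. The cluster Poisson varieties of Fock and Goncharov arise in this way from seeds with principal coefficients \cite{GHK}.

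\section{Exchange relations determined by a log-canonical chart}\label{charts}

Let $\TT$ be a torus with characters $z^a$, $a\in M$, and let $\tf=\operatorname{Hom}(M,\C)$ be the space of invariant vector fields on it. Fix a log-canonical bracket $\{z^a,z^b\}=\omega(a,b)z^{a+b}$, and put $\theta_a=z^{-a}\{z^a,\cdot\}\in\tf$.

Consider a divisorial valuation $\nu$ of $\C(\TT)$ with value group $\Z$. We call it \emph{admissible} if its ring $\O_\nu$ is closed under the bracket and the linear form $n(a)=\nu(z^a)$ on $M$ is nonzero. Let $\nu_n$ denote the valuation $\nu_n(\sum c_az^a)=\min\{n(a): c_a\neq0\}$. We say that $\nu$ is \emph{toric} if $\nu=\nu_n$. We say that $\nu$ is \emph{binomial} if there are a decomposition $M=\Z m\oplus M'$ and constants $c,e\in\C^*$ such that $n(m)=0$, $\omega(m,\cdot)=e\,n$, and
\[
\nu\Big(\sum_j P^jf_j\Big)=\min_j\big(j+\nu_n(f_j)\big)\qquad\text{for } P=1+cz^m,\quad f_j\in\C[M'].
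\]
Finally, let $\aa_\nu\subset\tf$ be the space of invariant vector fields that preserve $\O_\nu$.

\begin{lemma}\label{wall}
Let $\nu$ be admissible, and assume that
\begin{equation}\label{span}
\aa_\nu+\Span\{\theta_a: a\in M\}=\tf .
\end{equation}
If the maximal ideal of $\O_\nu$ is a Poisson ideal, then $\nu$ is toric. Otherwise $\nu$ is binomial, and $\aa_\nu$ annihilates $z^m$.
\end{lemma}

\begin{proof}
Write $M=\Z a\oplus n^\perp$ with $d=n(a)>0$. Choose a uniformizer $s$, so that $z^a=s^dw$ with $w$ a unit. Any $\xi\in\aa_\nu$ multiplies $z^a$ by a constant, so $\xi s\in s\O_\nu$. Hence $\nu(\xi f)\ge\nu(f)$ for all $f$.

For $b\in n^\perp$ the character $z^b$ is a unit, so $\theta_b\in\aa_\nu$. The field $\theta_a=d\,s^{-1}\{s,\cdot\}+w^{-1}\{w,\cdot\}$ belongs to $\aa_\nu$ if and only if the ideal $(s)$ is Poisson. In that case $\aa_\nu=\tf$ by \eqref{span}. Every term of a Laurent polynomial can be isolated by a polynomial in elements of $\tf$, and so $\nu$ is toric.

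Assume now that $(s)$ is not Poisson. Then $\aa_\nu$ is a hyperplane that does not contain $\theta_a$, and $v=\{s,\cdot\}$ induces a nonzero derivation of the residue field. This derivation kills the residue of $z^b$ for $b\in n^\perp$, since $v(z^b)=-z^b\theta_b(s)\in(s)$. The transcendence degree of the residue field equals the rank of $n^\perp$. Therefore the map from $\C[n^\perp]$ to the residue field has a nonzero kernel.

The kernel is a prime ideal stable under $\aa_\nu$, and the orbits of $\aa_\nu$ in $\operatorname{Spec}\C[n^\perp]$ have codimension at most one. So the kernel is generated by a single irreducible Laurent polynomial, which is an eigenvector of $\aa_\nu$. The differences of its exponents lie on the line annihilated by $\aa_\nu$. It follows that the generator can be taken to be $P=1+cz^m$, where $m\in n^\perp$ is a primitive vector on this line. The character $z^m$ is killed by $\theta_b$ for $b\in n^\perp$, but not by $\theta_a$. This gives $\omega(m,\cdot)=e\,n$ with $e\ne0$.

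Write $P=s^jg$ with $g$ a unit and $j\ge1$. The bracket $\{z^a,P\}$ is a nonzero multiple of $z^{a+m}$, so it has valuation $d$. On the other hand,
\[
\{s^dw,s^jg\}=s^{d+j-1}\big(d\,w\,v(g)-j\,g\,v(w)\big)+s^{d+j}\{w,g\}.
\]
Hence $j=1$, and $v$ does not kill the residue of $g^d/w=P^d/z^a$. This residue is therefore transcendental over the residues of $\C[n^\perp]$. Choose $M''$ with $n^\perp=\Z m\oplus M''$. The residues of $P^d/z^a$ and of a basis of characters of $M''$ are algebraically independent. This is the required formula for $\nu$, with $M'=\Z a\oplus M''$.
\end{proof}

\begin{proposition}\label{assemble}
Let $\nu_i$, $i\in I$, be finitely many admissible valuations, each of them toric or binomial. Assume that the vectors $m_k$ of the binomial ones are linearly independent. Then the ring
\[
\{f\in\C[M]:\nu_i(f)\ge0\text{ for all } i\}
\]
is the degree zero part of a graded upper cluster algebra of full rank, and the bracket extends to a compatible one.
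\end{proposition}

\begin{proof}
Since the $m_k$ are independent, we may rescale the characters so that $P_k=1+z^{m_k}$ for all $k$. Put $b_{ik}=n_i(m_k)$. If $\nu_i$ and $\nu_k$ are binomial, the skew-symmetry of $\omega$ gives $e_kb_{ki}=-e_ib_{ik}$. Replacing $m_k$ by $-m_k$ changes the sign of $e_k$ and does not affect $\nu_k$. So we may assume that $e_i/e_k$ is a positive rational number whenever $b_{ik}\ne0$. The square matrix $(b_{ik})$ is then skew-symmetrizable.

Adjoin indeterminates $x_i$, $i\in I$, and grade $\C[M][x_i^{\pm1}]$ by the exponents of the $x_i$. Put $y^a=z^a\prod_ix_i^{-n_i(a)}$. The extended cluster consists of the $x_i$ and of the $y^a$, where $a$ runs over a basis of $M$. The variable $x_k$ is mutable if $\nu_k$ is binomial. The other $x_i$ are frozen, and the $y^a$ are frozen and invertible. The $k$th column of $B$ is the exponent vector of $z^{m_k}=y^{m_k}\prod_i x_i^{b_{ik}}$. Thus $B$ has full rank, and $x_kx_k'$ is a monomial multiple of $P_k$.

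Extend $\nu_i$ by $\hat\nu_i(\sum_d f_dx^d)=\min_d(\nu_i(f_d)+d_i)$, where $f_d\in\C[M]$. If $\nu_i$ is toric, then $\hat\nu_i$ is the order of vanishing along $x_i$ in our extended cluster. Let $\nu_k$ be binomial, and write $F=\sum_jx_k^jF_j$, where the $F_j$ are Laurent polynomials in the remaining variables of the extended cluster. Then $\hat\nu_k(F)=\min_j(j+\ord_{P_k}F_j)$. So $\hat\nu_k(F)\geq0$ exactly when $F$ is a Laurent polynomial in the cluster adjacent in direction $k$. By \eqref{upper}, $\UU$ consists of the Laurent polynomials on which all $\hat\nu_i$ are nonnegative. Its degree zero part is the given ring.

The exponent of $x_k$ is a linear form on the lattice of all Laurent monomials, and it restricts to $n_k$ on $M$. As the $m_k$ are independent, $\omega$ extends to a skew form on the larger lattice such that $\omega(m_k,\cdot)$ is $e_k$ times this exponent. This is condition \eqref{compat}.
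\end{proof}

On a factorial variety no grading is needed.

\begin{theorem}\label{criterion}
Let $X$ be a normal Poisson variety with trivial class group, and let $\TT\subset X$ be an open torus on which the bracket is log-canonical. Assume that a torus $H$ acts on $X$ preserving $\TT$, and that the Hamiltonian vectors together with the tangent vectors to the $H$-orbit span the tangent space at some point of $\TT$. Then $X$ has a regular complete cluster structure of full rank compatible with the bracket. The initial extended cluster consists of equations $x_i$ of the prime divisors in $X\setminus\TT$ and of a basis of $\O(X)^*/\C^*$. The variable $x_i$ is frozen if and only if its divisor is Poisson.
\end{theorem}

\begin{proof}
The listed functions form a basis of $\O(\TT)^*/\C^*=M$, and $n_i$ is the exponent of $x_i$. The connected group $H$ acts on $\TT$ by translations and preserves each boundary divisor. Hence the valuations $\nu_i$ of these divisors satisfy \eqref{span}, and Lemma~\ref{wall} applies. The $m_k$ are independent because the $n_k$ are and $\omega(m_k,\cdot)=e_kn_k$. Now repeat the proof of Proposition~\ref{assemble}, with $\C[M]$ as the Laurent ring and the $\nu_i$ in place of the $\hat\nu_i$.
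\end{proof}

\section{Belavin--Drinfeld brackets and their strata}\label{strata}

Let $G$ be a simply connected semisimple group with maximal torus $T$, opposite Borel subgroups $B_\pm=TN_\pm$, simple roots $\Pi$ and Weyl group $W$. Fix a pinning and a nondegenerate invariant form $\langle\cdot,\cdot\rangle$ on $\g=\n_-\oplus\h\oplus\n_+$, and identify $\h$ with $\h^*$. For $S\subset\Pi$, let $P_S^\pm\supset B_\pm$ be the standard parabolic subgroups, $U_S^\pm$ their unipotent radicals, and $G_S$ the derived subgroup of their Levi factor.

A \emph{Belavin--Drinfeld triple} is an isometry $\gamma:\Gamma_1\to\Gamma_2$ between subsets of $\Pi$ that has no periodic points. It induces an isomorphism $G_{\Gamma_1}\to G_{\Gamma_2}$, which we extend to a homomorphism $\gamma:U^+_{\Gamma_1}G_{\Gamma_1}\to G_{\Gamma_2}$ trivial on $U^+_{\Gamma_1}$. In particular, $\gamma$ is a nilpotent endomorphism of $N_+$ and of $\n_+$; its adjoint $\gamma^*$ acts on $\n_-$. An R-matrix in the class of $\gamma$ acts as $(1-\gamma)^{-1}$ on $\n_+$, as $-\gamma^*(1-\gamma^*)^{-1}$ on $\n_-$, and as $R_0$ on $\h$. Here $R_0+R_0^*=1$ and $R_0(\alpha-\gamma\alpha)=\alpha$ for $\alpha\in\Gamma_1$. Two R-matrices $R$, $R'$ in the classes of $\gamma$, $\gamma'$ define the Poisson bracket \cite{GSVple}
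\begin{equation}\label{bracket}
\{f_1,f_2\}=\langle R'\nabla^Lf_1,\nabla^Lf_2\rangle-\langle R\nabla^Rf_1,\nabla^Rf_2\rangle ,
\end{equation}
where $\nabla^L$ and $\nabla^R$ are the gradients along the curves $Xe^{t\xi}$ and $e^{t\xi}X$.

From now on we use the coordinate $Y=X\dot w_0^{-1}$, where $\dot w_0$ is the standard lift of the longest element. Put $\eta=(-w_0)(\gamma')^{-1}(-w_0)$. This is again a triple, written $\eta:\Gamma_3\to\Gamma_4$. Equip $\g\oplus\g$ with the form $\lla a,b\rra=\langle a_1,b_1\rangle-\langle a_2,b_2\rangle$. The images of $(R,R-1)$ and of $\Ad_{\dot w_0}(R',R'-1)$ are the Lagrangian subalgebras
\begin{align*}
\lf&=\n_\gamma\oplus\cc\oplus\{(\gamma^*x,x):x\in\n_-\},&\n_\gamma&=\{(x,\gamma x):x\in\n_+\},\\
\lf'&=\n_\eta\oplus\cc'\oplus\{(x,\eta^*x):x\in\n_-\},&\n_\eta&=\{(\eta x,x):x\in\n_+\}.
\end{align*}
Here $\cc$ and $\cc'$ are Lagrangian complements to the diagonal in $\h\oplus\h$. They contain the vectors $(\alpha,\gamma\alpha)$, $\alpha\in\Gamma_1$, and $(\eta\beta,\beta)$, $\be\in\Gamma_3$, respectively. Denote by $L$ and $L'$ the connected subgroups of $G\times G$ with Lie algebras $\lf$ and $\lf'$.

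Identify $T_YG$ with the diagonal of $\g\oplus\g$ by right translation. Formula \eqref{bracket} can then be restated as follows:
\begin{equation}\label{ham}
\parbox{0.85\textwidth}{every covector at $Y$ is represented by a unique $a\in\lf$ and by a unique $b\in\Ad_{(Y,Y)}\lf'$, and its Hamiltonian vector is $b-a$.}
\end{equation}
If we drop all terms containing $\gamma$ and $\eta$, but keep $\cc$ and $\cc'$, we obtain subalgebras $\lf_0$, $\lf_0'$ and a bracket $\{\cdot,\cdot\}_0$. In the coordinate $X$, it differs from the standard Poisson--Lie bracket by a constant bivector for the action of $T\times T$.

Let $\B=G/B_-$. Denote by $W^\gamma$ the set of $u\in W$ that are shortest in $W_{\Gamma_1}u$, and define $W^\eta$ similarly. The variety $\B$ is the disjoint union of the orbits $P^+_{\Gamma_1}uB_-$, $u\in W^\gamma$. Define
\[
\rho_\gamma:\B\to\B,\qquad \rho_\gamma(puB_-)=\gamma(p)B_-\quad\text{for } p\in U^+_{\Gamma_1}G_{\Gamma_1},\ u\in W^\gamma .
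\]
This is well defined because $u^{-1}$ keeps the positive roots of $G_{\Gamma_1}$ positive. On each orbit, $\rho_\gamma$ is a homogeneous fibration over $G_{\Gamma_2}B_-/B_-$. The map $\rho_\eta$ is defined in the same way. We have
\begin{equation}\label{equiv}
\begin{aligned}
\rho_\gamma(g_1x)&=g_2\rho_\gamma(x)&&\text{for }(g_1,g_2)\in L,\\
\rho_\eta(g_2x)&=g_1\rho_\eta(x)&&\text{for }(g_1,g_2)\in L'.
\end{aligned}
\end{equation}

For $u\in W^\gamma$ and $v\in W^\eta$, let $\tZ_{u,v}\subset G\times\B\times\B$ be the variety of triples $(Y,E,F)$ such that
\[
YF\in P^+_{\Gamma_1}uB_-,\quad E=\rho_\gamma(YF),\qquad Y^{-1}E\in P^+_{\Gamma_3}vB_-,\quad F=\rho_\eta(Y^{-1}E).
\]
Its image in $G$ is the \emph{stratum} $Z_{u,v}$. The flag $F$ is a fixed point of the \emph{monodromy}
\[
\Phi_Y=\rho_\eta\circ Y^{-1}\circ\rho_\gamma\circ Y:\B\to\B.
\]
Let $A=A(u,v)$ be the largest subset of $\Pi$ such that $uA\subset\Gamma_1$, $v\gamma uA\subset\Gamma_3$, and $\delta=\eta v\gamma u$ maps $A$ to itself. Then $\delta$ is an automorphism of the Dynkin diagram of $A$. Let $W_{u,v}$ be its fixed subgroup in $W_A$; this is again a Weyl group. The pair $(\gamma,\gamma')$ is aperiodic exactly when $A(e,e)=\varnothing$.

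For $J\subset\Gamma_1$ and $J'\subset\Gamma_3$, let $T_{J,J'}$ be the identity component of the group of pairs $(s,s')\in T\times T$ such that $\alpha(s)=(\gamma\alpha)(s)$ for $\alpha\in J$ and $\beta(s')=(\eta\beta)(s')$ for $\beta\in J'$. These tori act on $G$ by $Y\mapsto sYs'^{-1}$. The action of $T_{\Gamma_1,\Gamma_3}$ lifts to $\tZ_{u,v}$.

\begin{proposition}\label{partition}
{\rm (i)} The strata partition $G$. Each $Z_{u,v}$ is a smooth irreducible locally closed Poisson subvariety of codimension $\ell(u)+\ell(v)$.

{\rm (ii)} The variety $\tZ_{u,v}$ is smooth and irreducible. The map $\tZ_{u,v}\to Z_{u,v}$ is projective, and it is generically a Galois cover with group $W_{u,v}$.

{\rm (iii)} There are algebraically independent invertible Casimirs $\tau_O$ on $\tZ_{u,v}$, one for each $\delta$-orbit $O\subset A$. They are invariant under $T_{\Gamma_1,\Gamma_3}$, and $W_{u,v}$ acts on them by monomial substitutions.
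\end{proposition}

In (iii), the bracket is the unique extension of \eqref{bracket} to the finite field extension $\C(\tZ_{u,v})$. The proposition is proved in Section~\ref{proofpartition}. The stratum $Z_{e,e}$ is open. We call the normalization $\tG$ of $G$ in $\C(\tZ_{e,e})$ the \emph{Weyl cover} of $G$. It is an affine variety, and $G=\tG/W_{e,e}$.

\section{Cluster structures on Weyl covers}\label{mainsec}

\begin{theorem}\label{main}
Let $G$ be a simply connected semisimple group, and let $(\gamma,\gamma')$ be an arbitrary pair of Belavin--Drinfeld triples.

{\rm (i)} For all $u\in W^\gamma$ and $v\in W^\eta$, the variety $\tZ_{u,v}$ has a graded cluster structure compatible with every bracket \eqref{bracket} in the class of $(\gamma,\gamma')$.

{\rm (ii)} The Weyl cover $\tG$ has a graded cluster structure with the same property.

Consequently, each of the Poisson algebras $\O(Z_{u,v})$ and $\O(G)$ is the ring of invariants of $W_{u,v}$, respectively $W_{e,e}$, in the degree zero part of a graded upper cluster algebra.
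\end{theorem}

\begin{proof}
Fix $u$, $v$ and a bracket in the class, and write $\tZ=\tZ_{u,v}$. Put
\[
C=C_{u,v}=B_+uB_-\cap B_-v^{-1}B_+ .
\]
In the coordinate $X$ this is a double Bruhat cell, so it is a Poisson subvariety for $\{\cdot,\cdot\}_0$. For $V\in C$, define $t(V)\in T$ by $V\in N_+\dot u\,t(V)N_-$. We need three lemmas.

\begin{lemma}\label{cell}
The open subset of $\tZ$ on which $E$ and $F$ lie in $N_+B_-/B_-$ is isomorphic to $C$. Under this isomorphism, the projection to $G$ is a Poisson map $h_{u,v}:(C,\{\cdot,\cdot\}_0)\to(G,\{\cdot,\cdot\})$. It is given by
\begin{equation}\label{hmap}
h_{u,v}(V)=\cdots\gamma^2(V_+)\,\gamma(V_+)\cdot V\cdot\eta(V'_+)\,\eta^2(V'_+)\cdots,
\end{equation}
where $V_+,V'_+\in N_+$ are any elements such that $V\in V_+\dot uB_-$ and $V\in B_-\dot v^{-1}V'_+$.
\end{lemma}

\begin{lemma}\label{spanning}
{\rm (i)} The Hamiltonian vectors and the tangent vectors to the orbit of $T_{J,J'}$ span a subspace of $T_VC$ whose codimension is at most the dimension of
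\[
\{(x,\gamma x):x\in\Span J\}\cap\{(u\eta x',v^{-1}x'):x'\in\Span J'\}.
\]

{\rm (ii)} The $T\times T$-invariant rational functions on $C$ Poisson commute with the characters of $t(V)$.
\end{lemma}

\begin{lemma}\label{boundary}
The class group of $C$ is trivial. To each prime divisor $D\subset\tZ\setminus C$ one can assign sets $J_D\subset\Gamma_1$ and $J'_D\subset\Gamma_3$, each with at most one element, so that the following holds.

{\rm (i)} The valuation ring of $D$ is closed under the bracket and is preserved by the Lie algebra of $T_{J_D,J_D'}$.

{\rm (ii)} If $J_D=\{\alpha\}$ and $J'_D=\{\beta\}$, then $u\eta\beta\ne\pm\alpha$.

{\rm (iii)} Some character of $t(V)$ has a zero or a pole along $D$.

{\rm (iv)} If $D_1\ne D_2$, then $J_{D_1}\cap J_{D_2}=J'_{D_1}\cap J'_{D_2}=\varnothing$.
\end{lemma}

Lemmas~\ref{cell} and~\ref{spanning} are proved in Section~\ref{proofcell}, and Lemma~\ref{boundary} in Section~\ref{proofboundary}.

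\smallskip
(i) The generalized minors attached to a double reduced word identify an open subset $\TT\subset C$ with a torus \cite[Lemma 2.12]{BFZ}. They are homogeneous under $T\times T$ and log-canonical for the standard bracket \cite{KZ}, \cite[Section 4.3]{GSVbook}. Hence they are log-canonical for $\{\cdot,\cdot\}_0$. The ring $\O(\tZ)$ consists of the elements of $\O(\TT)$ that have no pole along the prime divisors $D\subset\tZ\setminus\TT$.

The valuations of these divisors are admissible and satisfy \eqref{span}. For $D$ meeting $C$, this follows from Lemma~\ref{spanning}(i) with $J=J'=\varnothing$, because $D$ is stable under $T\times T$. For the other divisors, use Lemma~\ref{spanning}(i) with $J=J_D$ and $J'=J'_D$; the intersection there is zero by Lemma~\ref{boundary}(ii). By Lemma~\ref{wall}, each of the valuations is toric or binomial.

It remains to check that the vectors $m_D$ of the binomial valuations are independent. Let $D\subset\tZ\setminus C$. The character $z^{m_D}$ is invariant under $T_{J_D,J'_D}$. So its weight under $T\times T$ lies in the span of the vectors $(\alpha-\gamma\alpha,0)$, $\alpha\in J_D$, and $(0,\beta-\eta\beta)$, $\beta\in J_D'$. The weight is nonzero. Indeed, otherwise $\omega(m_D,\cdot)=e_Dn_D$ would vanish on the characters of $t(V)$ by Lemma~\ref{spanning}(ii), contrary to Lemma~\ref{boundary}(iii). Since $\gamma$ and $\eta$ have no periodic points, the vectors $(\alpha-\gamma\alpha,0)$ and $(0,\beta-\eta\beta)$, taken over all $\alpha\in\Gamma_1$ and $\beta\in\Gamma_3$, are independent. By Lemma~\ref{boundary}(iv), the weights of these $z^{m_D}$ are independent.

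For $D$ meeting $C$, the weight of $z^{m_D}$ is zero. The forms $n_D$ of these divisors are independent because the class group of $C$ is trivial, and hence so are their $m_D$. Thus Proposition~\ref{assemble} applies.

The torus and the valuations do not depend on the bracket chosen in the class, and $\pm m_D$ is determined by the valuation. So the same seed satisfies \eqref{compat} for a suitable extension of every bracket in the class.

\smallskip
(ii) Take $u=v=e$. An element of $\O(\tZ)$ belongs to $\O(\tG)$ if and only if it is nonnegative at all valuations of $\C(\tZ)$ that lie over the prime divisors in $G\setminus Z_{e,e}$. These valuations are finite in number, and their rings are closed under the bracket, as the argument below shows. By Proposition~\ref{assemble} and part (i), it suffices to prove that they are toric.

By Proposition~\ref{partition}(i), the divisors in question are the closures of $Z_{s_\alpha,e}$, $\alpha\notin\Gamma_1$, and of $Z_{e,s_\beta}$, $\beta\notin\Gamma_3$. The two cases are symmetric, so consider the first. The open set $P^+_{\{\alpha\}}B_-/B_-$ is isomorphic to $U^+_{\{\alpha\}}\times\mathbb P^1$. Since $\gamma$ kills the root subgroup of $\alpha$, the element $\gamma(V_+)$ in \eqref{hmap} depends only on the first coordinate of $VB_-$. Hence $h_{e,e}$ extends regularly across the divisor $C_{s_\alpha,e}\subset G$, and it restricts there to $h_{s_\alpha,e}$. So the valuation of $C_{s_\alpha,e}$ lies over the closure of $Z_{s_\alpha,e}$. This valuation is admissible and invariant under $T\times T$, and its maximal ideal is Poisson. By Lemmas~\ref{spanning}(i) and~\ref{wall}, it is toric.

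The other valuations over the same divisor are its conjugates under $W_{e,e}$, which acts by Poisson automorphisms. A divisorial valuation is toric if and only if the invariant volume form $\Omega$ of $\TT$ has a pole along it; see \cite[Section 1]{GHK}. It is therefore enough to show that $W_{e,e}$ preserves $\Omega$ up to sign.

Let $\tau_1,\dots,\tau_k$ be the functions of Proposition~\ref{partition}(iii). They are units on $\TT$, hence independent characters up to constant factors. For $J=\Gamma_1$ and $J'=\Gamma_3$, the intersection in Lemma~\ref{spanning}(i) is isomorphic to the space of vectors fixed by $\delta=\eta\gamma$, which has dimension $k$. So the fields $\theta_a$ and the Lie algebra of $T_{\Gamma_1,\Gamma_3}$ span the common kernel of the forms $d\log\tau_i$. Let $\pi$ be the Poisson bivector and $2j$ its rank on $\TT$. For suitable $\xi_1,\dots,\xi_l$ in that Lie algebra, the polyvector $\pi^j\wedge\xi_1\wedge\dots\wedge\xi_l$ is a nonzero constant multiple of the contraction of $\Omega^{-1}$ with $d\log\tau_1\wedge\dots\wedge d\log\tau_k$. The group $W_{e,e}$ preserves $\pi$ and the $\xi_i$, since they are lifted from $G$. It preserves $d\log\tau_1\wedge\dots\wedge d\log\tau_k$ up to sign. Hence it preserves $\Omega$ up to sign, and (ii) is proved.

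\smallskip
Finally, $Z_{u,v}$ is normal and $\tZ_{u,v}\to Z_{u,v}$ is projective. So $\O(\tZ_{u,v})$ is stable under $W_{u,v}$, and its ring of invariants is $\O(Z_{u,v})$. The same is true for $\tG\to G$.
\end{proof}

\begin{remark}
(i) For trivial triples, the strata are the double Bruhat cells and the covers are trivial.

(ii) The group $W_{u,v}$ acts by Poisson automorphisms. We do not claim that they are compositions of mutations. The Poisson dual of \cite{GV} is not treated here.
\end{remark}

\section{Examples: Poisson--Lie groups and Drinfeld doubles}\label{examples}

Let $R=R'$, so that \eqref{bracket} is a Poisson--Lie bracket. If $w_0=-1$, then $\eta=\gamma^{-1}$. Hence $A(e,e)=\Gamma_1$, the map $\delta$ is the identity, and $W_{e,e}=W_{\Gamma_1}$. Theorem~\ref{main} thus gives cluster structures on the Weyl covers of all quasitriangular Poisson--Lie groups of Belavin--Drinfeld type, including those of types $B_n$, $C_n$, $D_{2n}$, $E_7$, $E_8$ and $F_4$, where no nontrivial triple is aperiodic.

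For the triple $\alpha_1\mapsto\alpha_2$, $\alpha_5\mapsto\alpha_4$ of $SL_6$ considered in \cite{GSVper}, we get $A(e,e)=\{\alpha_1,\alpha_5\}$ and $W_{e,e}=S_2\times S_2$. The two factors match the two quadratic exchange relations found there.

Now consider the Drinfeld double $D(G)=G\times G$. Let $P$ be the projection of $\g\oplus\g$ onto the image of $(R,R-1)$ along the diagonal, and define $P'$ similarly using $R'$. Up to sign, the bracket on $D(G)$ attached to the pair $(R,R')$ is given by \eqref{bracket} with the form $\lla\cdot,\cdot\rra$ and the operators $P$, $P'$; cf.~\cite{GSVdouble,Vo}.

\begin{corollary}\label{double}
For every simply connected semisimple $G$ and every pair of Belavin--Drinfeld triples, $\O(D(G))$ is the ring of invariants of $W\times W_{e,e}$ in the degree zero part of a graded upper cluster algebra compatible with the bracket of the double.
\end{corollary}

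\begin{proof}
We rewrite the bracket in terms of the form $\langle\cdot,\cdot\rangle\oplus\langle\cdot,\cdot\rangle$. This replaces $P$ by the operator $(x,y)\mapsto P(x,-y)$. Adding the same invariant operator $(x,y)\mapsto(0,y)$ on both sides of \eqref{bracket} does not change the bracket. So we may use
\[
R_D(x,y)=\big(R(x+y),\,R(x+y)-x\big)
\]
and the analogous $R'_D$. The image of $(R_D,R_D-1)$ consists of the elements $((a_1,c),(c,a_2))$ with $(a_1,a_2)\in\lf$ and $c\in\g$. Therefore $R_D$ is a Belavin--Drinfeld R-matrix of $\g\oplus\g$. Its triple maps the second copy of $\Pi$ identically onto the first, and maps $\Gamma_1$ in the first copy by $\gamma$ to $\Gamma_2$ in the second. It has no periodic points because $\gamma$ has none. For the open stratum, the map $\delta$ of the double is the identity on the second copy of $\Pi$, and it is the map $\eta\gamma$ on the first. Now apply Theorem~\ref{main}(ii) to $G\times G$.
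\end{proof}

For the standard double of $SL_n$, the Weyl cover adjoins the eigenvalues of $X_1^{-1}X_2$, where $(X_1,X_2)\in D(SL_n)$. Their elementary symmetric functions are, up to sign, the exchange coefficients of \cite{GSVdouble,GSVper}.

\section{Properties of the strata}\label{proofs}

We begin with two observations.

First, $N\mapsto\gamma(N)^{-1}N$ is an automorphism of the variety $N_+$, with inverse $V_+\mapsto\cdots\gamma^2(V_+)\gamma(V_+)V_+$. The same holds for $N'\mapsto N'\eta(N')^{-1}$. We call these the \emph{Lang maps}.

Second, in the definition of $\tZ=\tZ_{u,v}$, replace the occurrences of $Y$ in $YF$ and in $Y^{-1}E$ by two independent elements of $G$. The resulting variety fibers over the pairs $(E,F)$, and it is smooth of pure dimension $2\dim G-\ell(u)-\ell(v)$. By \eqref{equiv}, the group $L\times L'$ acts on it, compatibly with the two-sided action on $G\times G$. The $L'$-orbits in $G\times G$ are transversal to the diagonal. Hence $\tZ$ is smooth of pure dimension $\dim G-\ell(u)-\ell(v)$.

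By \eqref{ham}, Hamiltonian vector fields on $G$ lift to $\tZ$: a lifted field moves $E$ by an element of $\lf$ and $F$ by an element of $\lf'$. Either of these elements can be prescribed arbitrarily at a given point. Consequently,
\begin{equation}\label{move}
\parbox{0.85\textwidth}{at every point of $\tZ$, the lifted Hamiltonian fields move $E$ in all directions along $G_{\Gamma_2}B_-/B_-$, and they move $F$ in all directions along $G_{\Gamma_4}B_-/B_-$.}
\end{equation}
In particular, the open set of Lemma~\ref{cell} is dense in $\tZ$.

\subsection{The Poisson map}\label{proofcell}

\begin{proof}[Proof of Lemma~\ref{cell}]
Let $\mathcal C$ be the variety of triples $(Y,N,N')\in G\times N_+\times N_+$ such that
\[
Y_1=N^{-1}Y\eta(N')^{-1}\in\dot uB_-,\qquad Y_2=\gamma(N)^{-1}YN'^{-1}\in B_-\dot v^{-1}.
\]
Setting $E=\gamma(N)B_-$ and $F=\eta(N')^{-1}B_-$, we map $\mathcal C$ onto the open set in question. The fibers are the orbits of $N_+\cap uB_-u^{-1}$ and $N_+\cap vB_-v^{-1}$, acting on $N$ and $N'$. These groups are killed by $\gamma$ and $\eta$, respectively. Put
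\[
V=\gamma(N)^{-1}Y\eta(N')^{-1},\qquad V_+=\gamma(N)^{-1}N,\qquad V'_+=N'\eta(N')^{-1}.
\]
Then $V=V_+Y_1=Y_2V'_+$. The Lang maps identify $\mathcal C$ with the variety of all triples $(V,V_+,V'_+)$ such that $V\in V_+\dot uB_-\cap B_-\dot v^{-1}V'_+$. This is a bundle over $C$ with the same fibers as before. We obtain the isomorphism and formula \eqref{hmap}.

To compare the brackets, put $\mathbf S=(Y_1,Y_2)$. In $G\times G$ we have
\[
(Y,Y)=(N,\gamma N)\,\mathbf S\,(\eta N',N'),\qquad (V,V)=(V_+,1)\,\mathbf S\,(1,V'_+).
\]
Transport the data at $Y$ by $\Ad_{(N,\gamma N)}^{-1}$ and the data at $V$ by $\Ad_{(V_+,1)}^{-1}$. The two group elements differ by a diagonal factor, so the diagonal is sent to the same Lagrangian subspace $\tilde\g$ in both cases. The pairs of complements in \eqref{ham} become $(\lf,\Ad_{\mathbf S}\lf')$ and $(\lf_0,\Ad_{\mathbf S}\lf'_0)$. The tangent space of $\dot uB_-\times B_-\dot v^{-1}$ at $\mathbf S$ is
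\[
\yy=\Ad_u\bb_-\oplus\bb_-=\Ad_{\mathbf S}(\bb_-\oplus\Ad_v\bb_-),
\]
and $\yy^\perp=\Ad_u\n_-\oplus\n_-$.

A tangent vector $\zeta$ to $\mathcal C$ is a triple $(n,y,n')\in\n_\gamma\times\yy\times\Ad_{\mathbf S}\n_\eta$ whose sum lies in $\tilde\g$. Its images are
\[
dY(\zeta)=n+y+n',\qquad dV(\zeta)=(n-k)+y+(n'-k').
\]
Here $k\in\tilde\g\cap(\n_+\oplus\n_+)$ and $k'\in\tilde\g\cap\Ad_{\mathbf S}(\n_+\oplus\n_+)$ come from the variations of $\gamma(N)$ and $\eta(N')$. Moreover, $n-k\in\n_+\oplus0$ and $n'-k'\in\Ad_{\mathbf S}(0\oplus\n_+)$.

Let $a\in\lf$ and $b\in\Ad_{\mathbf S}\lf'$ represent a covector at $Y$. Write $a=-n_1+a_-$ and $b=n_1'+b_-$, where $n_1\in\n_\gamma$, $n_1'\in\Ad_{\mathbf S}\n_\eta$, and both $a_-$ and $\Ad_{\mathbf S}^{-1}b_-$ lie in $\bb_-\oplus\bb_-$. Let $q_1$ be the $\n_-$-part of the first component of $a_-$, and let $q_2$ be the $\n_-$-part of the second component of $\Ad_{\mathbf S}^{-1}b_-$. They belong to the Lie algebras of $G_{\Gamma_1}$ and $G_{\Gamma_3}$. Since $u\in W^\gamma$ and $v\in W^\eta$, we have $q_1\in\Ad_u\n_-$ and $q_2\in\Ad_v\n_-$. It follows that $a_-,b_-\in\yy$, and that $q=(q_1,\Ad_{Y_2}q_2)$ satisfies
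\[
q\in\yy^\perp,\qquad a_--q\in\lf_0,\qquad b_--q\in\Ad_{\mathbf S}\lf_0'.
\]

Thus $\zeta_1=(n_1,b_--a_-,n_1')$ is a tangent vector to $\mathcal C$, and $dY(\zeta_1)=b-a$ is the Hamiltonian vector of our covector. Let $k_1$, $k_1'$ be the corresponding corrections, and put
\[
\tilde a=a+k_1-q\in\lf_0,\qquad\tilde b=b-k_1'-q\in\Ad_{\mathbf S}\lf_0'.
\]
Then $\tilde b-\tilde a=dV(\zeta_1)\in\tilde\g$. So $\tilde a$ and $\tilde b$ represent a covector at $V$, whose Hamiltonian vector for $\{\cdot,\cdot\}_0$ is $dV(\zeta_1)$. It remains to show that the two covectors have the same pullback to $\mathcal C$. All the Lagrangian subspaces involved are isotropic, so
\begin{align*}
\lla a,dY(\zeta)\rra&=\lla a,y\rra+\lla a-b,n'\rra,\\
\lla\tilde a,dV(\zeta)\rra&=\lla\tilde a,y\rra+\lla\tilde a-\tilde b,n'-k'\rra=\lla\tilde a,y\rra+\lla\tilde a-\tilde b,n'\rra .
\end{align*}
The difference of the two expressions is
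\[
\lla k_1,y+n'\rra+\lla k_1',n'\rra=-\lla k_1,n\rra+\lla k_1',n'\rra .
\]
Both terms vanish, because $\n_+\oplus\n_+$ is isotropic.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{spanning}]
(i) Let $\hat\cc$ be the sum of $\cc$ and the diagonal copy of the Lie algebra of the first factor of $T_{J,J'}$. Define $\hat\cc'$ similarly. By \eqref{ham}, the span in question is the intersection of the diagonal with
\[
(\n_+\oplus\n_-)+\hat\cc+\Ad_{(V,V)}\big((\n_-\oplus\n_+)+\hat\cc'\big).
\]
Replacing $\hat\cc$ and $\hat\cc'$ by $\h\oplus\h$ gives all of $T_VC$. Up to the actions of $N_+\times N_-$ on the left and of $N_-\times N_+$ on the right, which preserve the respective summands, $(V,V)$ is a representative of $(u,v^{-1})$. So the codimension is at most that of $\hat\cc+\Ad_{(u,v^{-1})}\hat\cc'$ in $\h\oplus\h$. Finally, $\hat\cc^\perp=\{(x,\gamma x):x\in\Span J\}$ and $\hat\cc'^\perp=\{(\eta x',x'):x'\in\Span J'\}$.

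(ii) Extend the differential of an invariant function to a covector on $G$, and represent it by $a\in\lf_0$ and $b\in\Ad_{(V,V)}\lf_0'$. The covector vanishes on the $T\times T$-orbit. Since $\cc$ and $\cc'$ pair nondegenerately with the diagonal of $\h\oplus\h$, the components of $a$ and $\Ad_{(V,V)}^{-1}b$ in $\cc$ and $\cc'$ are zero. Hence $b-a$ is tangent to $N_+VN_-$, and $t$ is constant on this set.
\end{proof}

\subsection{The monodromy}\label{proofpartition}

\begin{proof}[Proof of Proposition~\ref{partition}]
A \emph{residue} of type $S\subset\Pi$ is a fiber of $\B\to G/P_S^-$. Write a residue as $\mathcal R=p\dot u_0G_SB_-/B_-$, where $p\in U^+_{\Gamma_1}G_{\Gamma_1}$ and $u_0$ is shortest in $W_{\Gamma_1}u_0W_S$. Put $S_0=S\cap u_0^{-1}\Gamma_1$. Every point of $G_SB_-/B_-$ has the form $ygwB_-$, where $y\in U^+_{S_0}\cap G_S$, $g\in G_{S_0}$, and $w\in W_S$ is shortest in $W_{S_0}w$. By the standard properties of distinguished double coset representatives \cite[Section 2.7]{Ca}, we have $u_0w\in W^\gamma$ and $\dot u_0y\dot u_0^{-1}\in U^+_{\Gamma_1}$. Hence
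\[
\rho_\gamma(p\dot u_0ygwB_-)=\gamma(p)\,\gamma(\dot u_0g\dot u_0^{-1})B_- .
\]
So $\rho_\gamma(\mathcal R)$ is a residue of type $\gamma u_0S_0$. It has the same dimension as $\mathcal R$ only if $u_0S\subset\Gamma_1$. In that case $\mathcal R$ lies in the single orbit $P^+_{\Gamma_1}u_0B_-$, and $\rho_\gamma$ restricts to an isomorphism on $\mathcal R$. The same statements hold for $\rho_\eta$.

For any $Y\in G$, the sets $\mathcal R_j=\Phi_Y^j(\B)$ therefore form a decreasing sequence of residues. The sequence stabilizes at a residue $\mathcal R_Y$, which contains all fixed points of $\Phi_Y$. On $\mathcal R_Y$, both $\rho_\gamma$ and $\rho_\eta$ act as isomorphisms, each within a single orbit. This determines a pair $(u,v)$. The map $\Phi_Y$ is an automorphism of the flag variety $\mathcal R_Y$, so it has a fixed point by \cite[Theorem 7.2]{St}. Thus $Y$ lies in exactly one stratum.

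The type of $\mathcal R_Y$ is contained in $A=A(u,v)$. Conversely, the residue of type $A$ through a fixed flag is mapped onto itself. So $\mathcal R_Y$ has type $A$, and $\Phi_Y$ acts on it as an inner automorphism of $G_A$ composed with $\delta$.

Let $Y\in Z_{u,v}$. Each $\mathcal R_j$ contains a fixed flag. By induction on $j$, the type of $\mathcal R_j$, the $P^+_{\Gamma_1}$-orbit of $Y\mathcal R_j$, and the $P^+_{\Gamma_3}$-orbit of $Y^{-1}\rho_\gamma(Y\mathcal R_j)$ depend only on $(u,v)$. Conversely, these data determine $(u,v)$. Prescribing the orbits one after another imposes locally closed conditions on $Y$, and on the resulting loci the next residue depends algebraically on $Y$. Hence $Z_{u,v}$ is locally closed, and $Y\mapsto\mathcal R_Y$ is a morphism on it.

It follows that $Z_{u,v}$ is isomorphic to the variety defined like $\tZ$, with $E$ and $F$ replaced by residues of types $\gamma uA$ and $A$. This variety is smooth by the argument given above for $\tZ$. The variety $\tZ$ is closed in the bundle over $Z_{u,v}$ with fibers $\mathcal R_Y$, so it is projective over $Z_{u,v}$. It is irreducible because $C$ is irreducible and dense in it. The stratum is Poisson because the Hamiltonian fields lift to $\tZ$.

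Let $O\subset A$ be a $\delta$-orbit and $\alpha\in O$. The map $\Phi_Y^{|O|}$ preserves the residue of type $\{\alpha\}$ through $F$, which is a projective line. Define $\tau_O$ as its multiplier at $F$. The groups $L\times L'$ and $T_{\Gamma_1,\Gamma_3}$ act on the pair $(\Phi_Y,F)$ by conjugation, so $\tau_O$ is an invariant Casimir.

On $C$, in the notation of Section~\ref{proofcell}, the monodromy is conjugate to the composition $\rho_\eta Y_2^{-1}\rho_\gamma Y_1$. The substitution $V\mapsto sV$, $s\in T$, replaces $Y_i$ by $sY_i$. It therefore multiplies $\tau_O$ by the value at $s$ of the character $\pm\sum_{\alpha\in O}(u\alpha-\gamma u\alpha)$. These characters are independent, and hence so are the $\tau_O$.

Since $\Phi_Y$ fixes $F$, it is conjugate to $b\delta$, where $b$ lies in the Borel subgroup of the adjoint group of $G_A$. The $\tau_O$ form a basis of the $\delta$-invariant characters of the maximal torus, evaluated on $b$. For generic values of the $\tau_O$, the element $b\delta$ is conjugate to $t\delta$ with $t$ in the torus. Its fixed flags are then isolated and fixed by the torus, so they are the points $wB_-$ with $w\in W_{u,v}$. Relative position of flags defines a simply transitive action of $W_{u,v}$ on them. This action changes the $\tau_O$ by monomial substitutions. Thus $\tZ\to Z_{u,v}$ is generically a Galois cover with group $W_{u,v}$, and the formula for the codimension follows as well.
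\end{proof}

\subsection{Boundary divisors}\label{proofboundary}

\begin{proof}[Proof of Lemma~\ref{boundary}]
For $w\in W_{\Gamma_1}$ and $w'\in W_{\Gamma_3}$, let $\tZ^{w,w'}\subset\tZ$ be given by the conditions $E\in N_+\gamma(w)B_-$ and $F\in N_+\eta(w')B_-$. Equivalently, there are $N,N'\in N_+$ such that
\[
YF=NwuB_-,\qquad Y^{-1}E=N'^{-1}w'vB_- .
\]
The choices of $(N,N')$ form a bundle over $\tZ^{w,w'}$ whose fibers are affine spaces of dimension $\ell(wu)+\ell(w'v)$. Put $g=N^{-1}YN'^{-1}$. The equations $E=\rho_\gamma(YF)$ and $F=\rho_\eta(Y^{-1}E)$ become
\[
gw'vB_-=N^{-1}\gamma(N)\,\gamma(w)B_-,\qquad g^{-1}wuB_-=N'\eta(N')^{-1}\,\eta(w')B_- .
\]
Using the Lang maps, we see that the same total space is a bundle over
\[
G^{[w,w']}=\{g\in G: gw'vB_-\in N_+\gamma(w)B_-,\ g^{-1}wuB_-\in N_+\eta(w')B_-\},
\]
whose fibers are affine spaces of dimension $\ell(w)+\ell(w')$. Hence the irreducible components of $\tZ^{w,w'}$ correspond to those of $G^{[w,w']}$, and their codimensions in $\tZ$ and in $G$ agree. For $w=w'=e$, we find that an affine space bundle over $C$ is open in $G$. So the class group of $C$ is trivial.

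By \eqref{move}, a divisor $D\subset\tZ\setminus C$ is the closure of a component of some $\tZ^{w,w'}$ with $\ell(w),\ell(w')\le1$. Put $J_D=\{\alpha\}$ if $w=s_\alpha$, and $J_D=\varnothing$ if $w=e$. Define $J'_D$ from $w'$ in the same way. We write $\sigma=\gamma\alpha$ and $\sigma'=\eta\beta$; note that $\sigma\ne\alpha$ and $\sigma'\ne\beta$.

\smallskip
\emph{Proof of {\rm (ii)} and {\rm (iv)}.} Let $\Delta_\sigma$ be the diagonal matrix coefficient of the lowest vector in the simple module with lowest weight $-\omega_\sigma$. It is an irreducible equation of the closure of $B_+s_\sigma B_-$. The sets $G^{[s_\alpha,e]}$ and $G^{[e,s_\beta]}$ are open in irreducible divisors, so each of them is irreducible or empty.

The set $G^{[s_\alpha,s_\beta]}$ is open in the common zero set of $\Delta_\sigma(g\dot s_\beta\dot v)$ and $\Delta_{\sigma'}(g^{-1}\dot s_\alpha\dot u)$. It can contain a divisor only if these two functions are proportional, and then it is irreducible. Both functions are matrix coefficients between extremal weight vectors. So they are proportional exactly when their weights agree, that is, when $s_\alpha u\omega_{\sigma'}=-\omega_\sigma$ and $s_\beta v\omega_\sigma=-\omega_{\sigma'}$. As $s_\alpha$ fixes $\omega_\sigma$ and $s_\beta$ fixes $\omega_{\sigma'}$, this is equivalent to
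\begin{equation}\label{coincide}
u\omega_{\sigma'}=-\omega_\sigma,\qquad v\omega_\sigma=-\omega_{\sigma'} .
\end{equation}

If \eqref{coincide} holds, each of $\alpha$ and $\beta$ determines the other. In addition, $\Delta_\sigma(g\dot v)$ is then proportional to $\Delta_{\sigma'}(g^{-1}\dot s_\alpha\dot u)$. On $G^{[s_\alpha,e]}$ the first of these functions vanishes and the second does not, so this set is empty. Likewise, $G^{[e,s_\beta]}$ is empty. This proves (iv). By \eqref{coincide}, $u\omega_{\sigma'}$ is orthogonal to $\alpha$, while it is not orthogonal to $u\sigma'$. This proves (ii).

\smallskip
\emph{Proof of {\rm (i)} and {\rm (iii)}.} The locus where $\tZ\to G$ is not an immersion is a proper closed subset, and it is invariant under the lifted Hamiltonian fields. By \eqref{move}, $D$ is not invariant, so it is not contained in this locus. Hence functions on $G$ supply local coordinates at a general point of $D$, and the bracket is regular there.

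Let $x_{\pm\alpha}$ be the root subgroups, and put
\begin{equation}\label{sl2}
g_\alpha(\epsilon)=\dot s_\alpha x_\alpha(\epsilon)=x_\alpha(-1/\epsilon)\,\alpha^\vee(1/\epsilon)\,x_{-\alpha}(1/\epsilon).
\end{equation}
We consider the case $J_D=\{\alpha\}$, $J'_D=\{\beta\}$. If one of the two sets is empty, the factors that involve the corresponding parameter $\epsilon$ or $\epsilon'$ are to be omitted. Let $\mathcal D$ be the variety of points of $\tZ$ together with $N,N'\in N_+$ and $\epsilon,\epsilon'\in\C$ such that
\[
YF=Ng_\alpha(\epsilon)uB_-,\qquad Y^{-1}E=N'^{-1}g_\beta(\epsilon')vB_- .
\]
On $\mathcal D$ we have $E=\gamma(N)g_\sigma(\epsilon)B_-$ and $F=\eta(N')^{-1}g_{\sigma'}(\epsilon')B_-$. The projection $\mathcal D\to\tZ$ is smooth. So the valuation of $D$ is the restriction of the valuation of a prime divisor $\hat D\subset\mathcal D$, on which $\epsilon$ and $\epsilon'$ vanish.

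Put $\hat V=\gamma(N)^{-1}Y\eta(N')^{-1}$, $\hat V_+=\gamma(N)^{-1}N$ and $\hat V'_+=N'\eta(N')^{-1}$. The Lang maps identify $\mathcal D$ with the variety of tuples $(\hat V,\hat V_+,\hat V'_+,\epsilon,\epsilon')$ such that
\begin{equation}\label{local}
\hat Vg_{\sigma'}(\epsilon')B_-=\hat V_+g_\alpha(\epsilon)uB_-,\qquad
\hat V^{-1}g_\sigma(\epsilon)B_-=\hat V'^{-1}_+g_\beta(\epsilon')vB_- .
\end{equation}
By \eqref{sl2}, where $\epsilon\epsilon'\ne0$ the corresponding point of $C$ is
\[
V=x_\sigma(1/\epsilon)\,\hat V\,x_{\sigma'}(-1/\epsilon').
\]
This description no longer involves the rest of $\gamma$ and $\eta$. The torus $T_{J_D,J_D'}$ acts on $\mathcal D$ by
\[
(\hat V,\hat V_+,\hat V'_+,\epsilon,\epsilon')\mapsto
\big(s\hat Vs'^{-1},\ s\hat V_+s^{-1},\ s'\hat V'_+s'^{-1},\ \epsilon/\alpha(s),\ \epsilon'/\beta(s')\big).
\]
This action sends $V$ to $sVs'^{-1}$. It preserves $\hat D$, since $\hat D$ is a component of the zero set of $\epsilon$ or $\epsilon'$ and the torus is connected. This proves (i).

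Finally, the first equation in \eqref{local} says that $\hat Vg_{\sigma'}(\epsilon')=\hat V_+g_\alpha(\epsilon)\dot u\hat b$, where $\hat b:\mathcal D\to B_-$ is a regular map. Substituting \eqref{sl2}, we find that $t(V)$ is the product of $(u^{-1}\alpha^\vee)(1/\epsilon)$, $\sigma'^\vee(\epsilon')$, and a regular map $\mathcal D\to T$. When both $\epsilon$ and $\epsilon'$ are present, the two cocharacters are independent by (ii). This proves (iii).
\end{proof}

\end{document}
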